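\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\naturals}{\mathbb{N}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Edir}{E^{\mathrm{dir}}}
\newcommand{\talg}{\tau_{\mathrm{alg}}}
\newcommand{\ttang}{\tau_{\mathrm{tang}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

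\begin{document}

\title[The Sharp Relativized Alon Bound]
{On the Relativized Alon Second Eigenvalue Conjecture:
A Short Proof of the Sharp Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{Primary 68R10}

\begin{abstract}
Friedman and Kohler proved, at the end of a series of six articles, that
their basic models of random covering maps of a regular Ramanujan graph have
{\em algebraic power} $+\infty$. This means that, by discarding covers that
contain certain ``tangles,'' one can make the probability of a new
eigenvalue outside the Alon bound smaller than any given negative power of
the degree of the cover.

In this article we give a short, self-contained proof, which works for every
regular base graph of degree at least three. It uses no asymptotic expansion
of traces and assumes no case of Alon's conjecture. We cut an eigenvector
into a part of small support, controlled by a union bound, and a bounded
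part, controlled by estimating one volume in two ways.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a $d$-regular graph $B$, and let $G\to B$ be a random covering map of
large degree $n$. The relativized Alon conjecture, now a theorem, says that
with high probability every new adjacency eigenvalue of $G$ is at most
$2\sqrt{d-1}+\epsilon$ in absolute value. This article concerns the ways in
which this bound can fail. One way is for $G$ to contain a {\em tangle}, a
subgraph with too many non-backtracking walks. Friedman and Kohler
\cite{FK5,FK6} measure the likelihood of tangles by an exponent $\ttang$,
and that of all other causes by an exponent $\talg$. The main theorem of
\cite{FK6} is that $\talg=+\infty$ in each of their {\em basic models},
provided that $B$ is Ramanujan.

Their proof has two stages. Articles~II--V of the series develop expansions
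of certified traces to every order in $1/n$, and conclude that a finite
$\talg$ would make new non-backtracking eigenvalues gather near one of
finitely many points. When $B$ is Ramanujan only $\pm(d-1)$ are possible,
and \cite{FK6} excludes these by a magnification estimate.

Shorter proofs of Friedman's theorem \cite{friedman_alon} and of its
relative version have been found by Bordenave \cite{bordenave},
Bordenave and Collins \cite{BC}, and Chen, Garza-Vargas, Tropp and van
Handel \cite{CGTV}. Sharp powers of $n$ have required more. The staircase
theorem of \cite{CGTV}, for the permutation model over a bouquet, combines
the polynomial method with Puder's analysis \cite{puder} of the higher
coefficients of expected traces. Recently Parraud \cite{parraud} obtained
matching tail bounds for the permutation model over general base graphs,
including irregular ones, from an explicit expansion to all orders together
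with that staircase theorem.

We prove the theorem of \cite{FK6} without any such expansion, replacing
both stages of its proof. All the basic models are handled together, and
the Ramanujan hypothesis is not needed; this confirms the regular case of
the conjecture in the introduction of \cite{FK6}. We do not treat irregular
$B$. Beyond elementary analysis and probability, we quote only the norm of
the regular tree and the textbook facts listed in
Subsection~\ref{su_gauss}.

Here is the idea. Truncation writes a new eigenvector as a vector of small
support plus a bounded vector. Small subgraphs of $G$ are nearly forests, so
the first part can violate the Alon bound only through a tangle. For the
second part, consider the vectors $y$ whose entries look Gaussian on each
fibre and for which $|\ip{y}{A_Gy}|$ is large. The expected volume of this
set is easy to bound. If $G$ has a bounded new vector that violates the Alon
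bound, then adding a small multiple of it to a Gaussian field on $G$ shows
that the volume is exponentially larger than this bound. By Markov's
inequality such $G$ are rare.

The closest earlier argument is Austin's proof \cite{austin} of strong
convergence for Haar unitary matrices. It also uses expected volumes of sets
of vectors, log-determinants, and small perturbations of a background coming
from the regular representation. Earlier, Guionnet and Husson \cite{GH}
bounded the probability of outliers of Wigner matrices by comparing a
spherical integral with its expectation. Backhausz and Szegedy \cite{BS}
applied entropy and Gaussian smoothing to eigenvectors of random regular
graphs, taking the eigenvalue bound from Friedman's theorem. Permutations
lack the rotation invariance of Haar unitaries. Our substitute is the
observation that a {\em new} perturbation of size $t$ gains order $t^2$ in
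the exponent of the volume, but moves the distribution of the entries by
only $O(t^3)$. Treating large and small entries separately goes back to Kahn
and Szemer\'edi \cite{FKS}. Section~\ref{se_small} uses a standard subgraph
count, the computation behind the Ihara--Bass formula \cite{bass}, and the
familiar device of bounding a spectral radius by orienting edges, as in
\cite{hayes}.

Section~\ref{se_defs} recalls the definitions, and Section~\ref{se_main}
states the results. Section~\ref{se_two} states one lemma for each part of
an eigenvector; these are proved in Sections~\ref{se_small}
and~\ref{se_flat} and combined in Section~\ref{se_proof}.
Section~\ref{se_matching}, which is not needed for the main theorem, derives
the matching bounds of order $n^{-\ttang}$.

\section{Review of the Main Definitions}\label{se_defs}

The terminology for graphs and models is that of \cite{FK6}.

\subsection{Basic Notation and Conventions}

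Throughout, $B$ is a fixed $d$-regular graph with $d\ge3$, and
$$
q=d-1,\qquad m=\#V_B,\qquad N=mn,\qquad [n]=\{1,\ldots,n\}.
$$
Vectors are real, and $\|\cdot\|$ is the Euclidean or operator norm. We
write $\vol$ for Lebesgue measure. Implied constants never depend on $n$ or
on the cover.

\subsection{Graphs, the Basic Models, Tangles}

A graph $G$ has a vertex set $V_G$ and a set $\Edir_G$ of directed edges.
Each $e\in\Edir_G$ has a tail $e_-$, a head $e_+$, and a reverse $\iota e$,
where $\iota$ is an involution that exchanges heads and tails. The orbits of
$\iota$ form the edge set $E_G$. A loop is a {\em half-loop} if
$\iota e=e$, and otherwise a {\em whole-loop}; these add $1$ and $2$,
respectively, to the degree. We count loops of both kinds, and pairs of
parallel edges, as cycles. The adjacency and Hashimoto matrices are given by
$$
(A_Gf)(x)=\sum_{e_-=x}f(e_+),\qquad
(H_GF)(e)=\sum_{e'_-=e_+,\ e'\ne\iota e}F(e'),
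$$
and $\mu_1(G)$ is the spectral radius of $H_G$ (zero if there are no edges).
The {\em order} of $G$ is $\ord(G)=\#E_G-\#V_G$. We identify a set
$S\subset V_G$ with the subgraph it induces, and $\#S$ is its number of
vertices.

A {\em $(\ge\nu,<r)$-tangle} is a connected graph $\psi$ with
$\mu_1(\psi)\ge\nu$ and $\ord(\psi)<r$. The graphs having no such subgraph
form the class ${\rm TangleFree}(\ge\nu,<r)$.

Permutations $\sigma(e)$ of $[n]$, for $e\in\Edir_B$, with
$\sigma(\iota e)=\sigma(e)^{-1}$ define a cover $G$ of $B$ on
$V_B\times[n]$. Its directed edge $(e,i)$ runs from $(e_-,i)$ to
$(e_+,\sigma(e)i)$ and has reverse $(\iota e,\sigma(e)i)$. In a {\em basic
model} $\cC_n(B)$, the permutations on distinct edges are independent, and:
\begin{enumerate}
\item on a half-loop, $\sigma(e)$ is a uniform involution with no fixed
point ($n$ even) or with one fixed point ($n$ odd), the parity of $n$ being
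fixed by the model;
\item on any other edge, $\sigma(e)$ is a uniform permutation, except that
the {\em cyclic} models use uniform $n$-cycles on whole-loops.
\end{enumerate}
From now on $G$ is drawn from a basic model, and $A=A_G$.

For $f\in\reals^{V_G}$ and $v\in V_B$, let $f_v\in\reals^n$ be the
restriction of $f$ to the fibre $\{v\}\times[n]$. Averaging over each fibre
is an orthogonal projection $P$ that commutes with $A$. A vector $f$ is
{\em new} if $Pf=0$, and the eigenvalues of $A$ on $\ker P$ are the {\em new
eigenvalues}. The number of these, with multiplicity, that exceed
$2\sqrt q+\epsilon$ in absolute value is denoted
${\rm NonAlon}_B(G;\epsilon)$. Recall that the adjacency operator of the
$d$-regular tree has norm $2\sqrt q$ \cite{kesten}.

\subsection{Gaussian Measures}\label{su_gauss}

Let $\gamma$ be the standard Gaussian measure on $\reals$. For
$y\in\reals^n$, let $L_y$ be the law of a uniformly chosen entry of $y$. For
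laws $\mu,\mu'$ on $\reals$ with finite second moments, $W_2(\mu,\mu')$ is
the least value of $(\EE|X-X'|^2)^{1/2}$ over all couplings of $X\sim\mu$
and $X'\sim\mu'$. We use the following facts.
\begin{enumerate}
\item $W_2$ is a metric, and convergence in $W_2$ is equivalent to weak
convergence together with convergence of second moments. If the entries of
$y,z\in\reals^n$ are similarly ordered, then $\|y-z\|=\sqrt n\,W_2(L_y,L_z)$
\cite[Chapters~2 and~7]{villani}.
\item Talagrand's inequality \cite{talagrand}: if $\mu$ has density $p$ with
respect to $\gamma$, then $W_2(\mu,\gamma)^2\le2\int p\log p\,d\gamma$.
Since $\log p\le p-1$, this gives
\begin{equation}\label{eq_talagrand}
W_2(\mu,\gamma)^2\le 2\Bigl(\int p^2\,d\gamma-1\Bigr).
\end{equation}
\item The Gaussian Poincar\'e inequality \cite[Chapter~3]{BLM}: if $Y$ is a
Gaussian vector with covariance matrix $\Sigma$ and $F$ is continuously
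differentiable, then
\begin{equation}\label{eq_poincare}
\Var F(Y)\le\|\Sigma\|\ \EE\|\nabla F(Y)\|^2 .
\end{equation}
\end{enumerate}

\section{The Main Theorems in this Article}\label{se_main}

\subsection{The Algebraic Power}

For $\sqrt q<\nu<q$, put $\epsilon'=\nu+q/\nu-2\sqrt q$ and
$$
\cE_n(\nu,r,\epsilon)=
\EE_{G\in\cC_n(B)}\bigl[\II_{{\rm TangleFree}(\ge\nu,<r)}(G)\,
{\rm NonAlon}_B(G;\epsilon'+\epsilon)\bigr].
$$

\begin{definition}
Let $\talg(\nu,r)$ be the supremum of those $\tau$ such that
$\cE_n(\nu,r,\epsilon)=O(n^{-\tau})$ for every $\epsilon>0$. The {\em
algebraic power} $\talg$ is the supremum of $\talg(\nu,r)$ over
$\sqrt q<\nu<q$ and $r\in\naturals$.
\end{definition}

In \cite{FK6}, $\talg(\nu,r)$ is the integer $\tau$ for which $\cE_n$ has
order exactly $n^{-\tau}$ for all small $\epsilon$, or $+\infty$ if $\cE_n$
decays faster than every power. Since $\cE_n$ is non-increasing in
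$\epsilon$, this is the number just defined. We make no use of the fact,
proved in \cite{FK5}, that one of these two cases always holds.

\subsection{Main Result of This Article}

\begin{theorem}\label{th_main}
For every basic model over a $d$-regular graph $B$ with $d\ge3$, we have
$\talg(\nu,r)\ge r-1$ for all $\sqrt q<\nu<q$ and $r\in\naturals$. In
particular, $\talg=+\infty$.
\end{theorem}

The main theorem of \cite{FK6} is the last assertion for Ramanujan $B$.
Since $G$ has only $N=mn$ eigenvalues, Theorem~\ref{th_main} follows at once
from the next statement.

\begin{theorem}\label{th_prob}
Consider a basic model over a $d$-regular graph $B$ with $d\ge3$. Let
$\nu\ge\sqrt q$, $r\in\naturals$ and $\epsilon>0$. With probability
$1-O(n^{-r})$, at least one of the following holds:
\begin{enumerate}
\item $G$ contains a $(\ge\nu,<r)$-tangle with at most
$(4d+1)r\nu/\epsilon$ vertices;
\item every new eigenvalue of $G$ is at most $\nu+q/\nu+\epsilon$ in
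absolute value.
\end{enumerate}
\end{theorem}

A connected graph of order less than $1$ has $\mu_1\le1$. So the case $r=1$,
$\nu=\sqrt q$ is the relativized Alon conjecture for these models.

\subsection{The Tangle Power}

A graph {\em occurs} in the model if, for all large $n$ allowed by the
model, it is isomorphic to a subgraph of some cover in $\cC_n(B)$. The {\em
tangle power} $\ttang$, a positive integer, is the least order of a
connected graph $\psi$ that occurs and has $\mu_1(\psi)>\sqrt q$.

\begin{corollary}\label{co_matching}
For every basic model over a $d$-regular graph with $d\ge3$, and every
sufficiently small $\epsilon>0$, there are $C,C'>0$ such that for large $n$
$$
C'n^{-\ttang}\le\Prob\bigl[{\rm NonAlon}_B(G;\epsilon)>0\bigr]
\le Cn^{-\ttang}.
$$
\end{corollary}

For Ramanujan $B$ this is in \cite{FK6}; for the permutation model see also
\cite{CGTV,parraud}.

\section{Small Supports and Flat Vectors}\label{se_two}

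We bound the quadratic form of $A$ on two classes of vectors. Tangles matter
only for the first class, and being new matters only for the second.

\begin{lemma}\label{le_small}
Let $\nu>1$, $r\in\naturals$ and $\theta>0$. There is an $\alpha>0$ such
that with probability $1-O(n^{-r})$, either $G$ contains a
$(\ge\nu,<r)$-tangle with at most $r\nu/\theta$ vertices, or
$$
|\ip{g}{Ag}|\le(\nu+q/\nu+\theta)\|g\|^2
$$
for every $g$ supported on at most $\alpha n$ vertices.
\end{lemma}

\begin{definition}
A vector $f\in\reals^{V_G}$ is {\em $K$-flat} if it is new, $\|f\|^2=N$, and
$\|f\|_\infty\le K$.
\end{definition}

\begin{lemma}\label{le_flat}
Let $K>0$, $\lambda>2\sqrt q$ and $r\in\naturals$. With probability
$1-O(n^{-r})$, every $K$-flat $f$ satisfies $|\ip{f}{Af}|<\lambda N$.
\end{lemma}

\section{Vectors of Small Support}\label{se_small}

\subsection{The Counting Argument}

\begin{lemma}\label{le_count}
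Let $C_0=4^d\ee m$. For $1\le s\le n/(4d)$ and real $j\ge0$, the expected
number of $S\subset V_G$ with $\#S=s$ and $\ord(S)\ge j$ is at most
$C_0^s(s/n)^j$.
\end{lemma}

\begin{proof}
Rounding up, we may assume that $j$ is an integer. Fix $S$. If
$\ord(S)\ge j$, then among the $ds$ directed edges with tails in $S$ there
are $s+j$ that represent distinct edges and have their heads in $S$. In
particular $s+j\le ds$. Fix one of the at most $2^{ds}$ choices of these
directed edges, and reveal their heads in turn, abandoning the choice if one
is the reverse of an earlier one. In each basic model, after $k$ edges have
been revealed, any given vertex is the head of a given unrevealed directed
edge with probability at most $1/(n-2k-1)$, which is at most $2/n$ for
$k<ds$. So the expectation is at most
$$
\binom Ns2^{ds}(2s/n)^{s+j}
\le(\ee mn/s)^s\,4^{ds}(s/n)^{s+j}=C_0^s(s/n)^j.\qedhere
$$
\end{proof}

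\subsection{A Bound From the Hashimoto Matrix}

\begin{lemma}\label{le_ihara}
If $\nu>1$ and $S$ is a graph with $\mu_1(S)<\nu$, then for all $g$
$$
\ip{g}{A_Sg}\le\sum_{x\in V_S}\Bigl(\nu+\frac{\deg_S(x)-1}{\nu}\Bigr)g(x)^2.
$$
\end{lemma}

\begin{proof}
Let $\Delta$ be the diagonal matrix of degrees. The symmetric matrix
$Q(z)=zI+(\Delta-I)/z-A_S$ is positive definite for large $z$, so it
suffices to show that it is invertible for all $z\ge\nu$. Suppose that
$Q(z)f=0$, and set $F(e)=zf(e_+)-f(e_-)$. Then
$$
(H_SF)(e)=z(A_Sf)(e_+)-\bigl(\deg_S(e_+)-1\bigr)f(e_+)-zf(e_-)=zF(e).
$$
As $z>\mu_1(S)$, we get $F=0$. Now $F(e)=F(\iota e)=0$ gives
$(z^2-1)f(e_+)=0$. At an isolated vertex $x$, the equation $Q(z)f=0$ gives
$(z^2-1)f(x)=0$ directly. Hence $f=0$.
\end{proof}

\subsection{Proof of Lemma~\ref{le_small}}

\begin{proof}[Proof of Lemma~\ref{le_small}]
Put $\eta=\theta/\nu$, and choose $0<\alpha\le1/(4d)$ with
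$C_0\alpha^\eta\le1/2$. By Lemma~\ref{le_count}, the probability that some
$S$ with $\#S\le\alpha n$ has $\ord(S)\ge\max(r,\eta\,\#S)$ is at most
$$
\sum_{1\le s\le\alpha n}C_0^s(s/n)^{\max(r,\eta s)}
\le\sum_{s\ge1}C_0^s(s/n)^r\alpha^{\eta s-r}=O(n^{-r}).
$$
Assume that there is no such set, and no tangle as in the statement. Let $g$
have support $U$, with $\#U\le\alpha n$. Replacing $g$ by $|g|$, we may
assume that $g\ge0$.

Choose $S\subset U$, possibly empty, to maximize $\ord(S)-\eta\,\#S$. Each
component $S'$ of $S$ has $\ord(S')\ge\eta\,\#S'$, since otherwise deleting
it would increase this quantity. Therefore $\ord(S')<r$ and $\#S'<r/\eta$.
As $S'$ is not a tangle, $\mu_1(S')<\nu$. So Lemma~\ref{le_ihara} applies
to $S$.

List $U\setminus S$ as $x_1,x_2,\ldots$ with $g(x_1)\ge g(x_2)\ge\cdots$.
Let $b_k$ be the number of edges joining $x_k$ to
$S\cup\{x_1,\ldots,x_k\}$, each loop counted once. The maximality of $S$
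gives $b_1+\cdots+b_k\le(1+\eta)k$ for all $k$, so summation by parts yields
\begin{equation}\label{eq_abel}
\sum_kb_k\,g(x_k)^2\le(1+\eta)\sum_kg(x_k)^2 .
\end{equation}
A half-loop counted by $b_k$ contributes $g(x_k)^2\le\nu g(x_k)^2$ to
$\ip g{Ag}$. Any other edge counted by $b_k$, with other endpoint $y$,
contributes
$$
2g(x_k)g(y)\le\nu g(x_k)^2+g(y)^2/\nu .
$$
A vertex $x\in S$ plays the role of $y$ at most $d-\deg_S(x)$ times, and
$x_k$ does so at most $d-b_k$ times. Adding the bound of
Lemma~\ref{le_ihara} for the edges inside $S$, we get
$$
\ip g{Ag}\le\Bigl(\nu+\frac q\nu\Bigr)\sum_{x\in S}g(x)^2
+\sum_k\Bigl(\bigl(\nu-\tfrac1\nu\bigr)b_k+\frac d\nu\Bigr)g(x_k)^2 .
$$
By \eqref{eq_abel} this is at most $(\nu+q/\nu+\eta\nu)\|g\|^2$.
\end{proof}

\section{Flat Vectors}\label{se_flat}

We prove Lemma~\ref{le_flat} by bounding the volume of the following set,
from above on average and from below when $G$ has an offending flat vector.

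\begin{definition}
A vector $y\in\reals^{V_G}$ is {\em $\delta$-Gaussian} if
$W_2(L_{y_v},\gamma)\le\delta$ for each $v\in V_B$. We set
$$
\cY_G(\delta,\rho)=\bigl\{y\in\reals^{V_G}\ \bigm|\
\text{$y$ is $\delta$-Gaussian and }|\ip y{Ay}|\ge\rho dN\bigr\}.
$$
\end{definition}

\subsection{The Expected Volume}

\begin{lemma}\label{le_upper}
For fixed $0<\delta\le1$ and $0<\rho\le3/4$, and for large $n$,
$$
\EE\bigl[\vol\cY_G(\delta,\rho)\bigr]
\le(2\pi\ee)^{N/2}(1-\rho^2)^{dN/4}\,\ee^{10\delta dN}.
$$
\end{lemma}

\begin{proof}
The $\delta$-Gaussian vectors lie in the ball of radius $(1+\delta)\sqrt N$,
whose volume is at most $(2\pi\ee)^{N/2}\ee^{\delta N}$. By Fubini's theorem
it suffices to show, uniformly over $\delta$-Gaussian $y$, that
\begin{equation}\label{eq_fixed_y}
\Prob\bigl[|\ip y{Ay}|\ge\rho dN\bigr]
\le n^{O(1)}(1-\rho^2)^{dN/4}\ee^{9\delta dN}.
\end{equation}
A uniform permutation is an $n$-cycle with probability $1/n$, so we may
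assume that the model is not cyclic.

We generate $G$ from a standard Gaussian vector
$\xi=(\xi_e)_{e\in\Edir_B}\in\reals^{dN}$, where $\xi_e\in\reals^n$. For
each $e$, let $\pi_e$ be the permutation of $[n]$ for which
$\tilde y_e=y_{e_-}\circ\pi_e$ is ordered like $\xi_e$, ties in $y$ being
broken by a fixed rule. The $\pi_e$ are independent and uniform. Let
$\kappa_e$ be a fixed involution with at most one fixed point if $e$ is a
half-loop, and the identity otherwise. Then the permutations
$\sigma(e)=\pi_{\iota e}\kappa_e\pi_e^{-1}$ have the law of the model, and
$$
\ip y{Ay}=\ip{\tilde y}{J\tilde y},
$$
where $J$ is the permutation matrix of $(e,i)\mapsto(\iota e,\kappa_ei)$.
This is a non-random involution with $O(1)$ fixed points.

Let $\cG$ be the event that $W_2(L_{\xi_e},\gamma)\le\delta$ for all $e$. By
the law of large numbers it has probability at least $1/2$ for large $n$. It
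depends only on the sorted entries of each $\xi_e$, and so is independent of
the $\pi_e$, and hence of $G$. On $\cG$ we have
$\|\tilde y-\xi\|\le2\delta\sqrt{dN}$, and both $\tilde y$ and $\xi$ have
norm at most $(1+\delta)\sqrt{dN}$. Therefore
$\Prob[\ip y{Ay}\ge\rho dN]$ is at most twice the probability that
\begin{equation}\label{eq_xi_event}
\ip\xi{J\xi}\ge(\rho-8\delta)dN\quad\text{and}\quad
\|\xi\|^2\le(1+3\delta)dN .
\end{equation}
Since $(I+\rho J)^{-1}=(I-\rho J)/(1-\rho^2)$, the centred Gaussian law of
covariance $I+\rho J$ has density
$$
\det(I+\rho J)^{-1/2}
\exp\Bigl(\frac{\rho\ip\xi{J\xi}-\rho^2\|\xi\|^2}{2(1-\rho^2)}\Bigr)
$$
with respect to the law of $\xi$. This density has mean one, and under
\eqref{eq_xi_event} the exponent is at least $-9\delta dN$. Also
$\det(I+\rho J)=O(1)(1-\rho^2)^{dN/2}$. By Markov's inequality,
\eqref{eq_xi_event} has probability at most
$O(1)(1-\rho^2)^{dN/4}\ee^{9\delta dN}$. The same argument with $-J$ in
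place of $J$ bounds the other tail, which proves \eqref{eq_fixed_y}.
\end{proof}

\subsection{A Gaussian Field on a Tree-Like Cover}

Fix $r$ and $\ell$. If $G$ has at least $\sqrt n$ vertex-disjoint cycles of
length at most $\ell$, then the unions of $2r+2$ of them give at least a
constant times $n^{r+1}$ vertex sets of bounded size and non-negative order.
By Lemma~\ref{le_count} with $j=0$ and Markov's inequality, this has
probability $O(n^{-r-1})$. We can therefore let $\ell=\ell(n)$ tend to
infinity so slowly that the probability is $O(n^{-r})$. Call $G$ {\em
tree-like} if it has fewer than $\sqrt n$ disjoint cycles of length at most
$\ell(n)$.

In a tree-like $G$, for each fixed $R$, all but $O(\sqrt n)$ balls of radius
$R$ are trees. Indeed, any other ball contains a cycle of length at most
$2R+1$, and so meets a fixed maximal disjoint family of such cycles.

\begin{lemma}\label{le_field}
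Fix $u$ with $|u|<1/\sqrt q$. Each tree-like $G$ has a positive definite
matrix $\Sigma$, indexed by $V_G$, with $\|\Sigma\|=O(1)$ and
\begin{gather*}
\sum_{x\in V_G}|\Sigma_{xx}-1|+\sum_{e\in\Edir_G}|\Sigma_{e_-e_+}-u|=o(N),\\
\log\det\Sigma=\frac{dN}2\log(1-u^2)+o(N).
\end{gather*}
\end{lemma}

\begin{proof}
Let $T$ be the $d$-regular tree, with a vertex $o$. The function
$$
\phi_u(z)=\frac{1-u^2}{1-uz+qu^2}
$$
is positive and continuous on $[-2\sqrt q,2\sqrt q]$. The vector
$x\mapsto u^{\dist(o,x)}$ is square summable, and $(1+qu^2)I-uA_T$ takes it
to $1-u^2$ times the indicator of $o$. Hence
$\phi_u(A_T)_{ox}=u^{\dist(o,x)}$. Since
$\partial_u\log\phi_u(z)=\bigl((z-2qu)\phi_u(z)-2u\bigr)/(1-u^2)$, it
follows that
$$
\partial_u\bigl(\log\phi_u(A_T)\bigr)_{oo}
=\frac{(d-2q-2)u}{1-u^2}=-\frac{d\,u}{1-u^2}.
$$
Integrating from $0$ gives $(\log\phi_u(A_T))_{oo}=(d/2)\log(1-u^2)$.

Extend $\phi_u$ from $[-2\sqrt q,2\sqrt q]$ to a positive continuous
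function $\phi$ on $[-d,d]$, and set $\Sigma=\phi(A)$. For a fixed
polynomial $p$, the entries of $p(A)$ on the diagonal and on edges equal the
corresponding entries of $p(A_T)$, with $O(\sqrt n)$ exceptions. Changing
$p$ by at most $\beta$ on $[-d,d]$ changes every entry of either matrix by
at most $\beta$. The lemma follows by approximating $\phi$ and $\log\phi$
uniformly by polynomials.
\end{proof}

\subsection{A Third Order Estimate}

The next lemma is the reason for requiring flat vectors to be new.

\begin{lemma}\label{le_third}
Let $X$ be a random variable with $\EE X=0$ and $|X|\le K$, and let
$\zeta\sim\gamma$ be independent of $X$. For $0<t\le1/(2K)$, the law $\mu$
of $(1-t^2\EE X^2)^{1/2}\zeta+tX$ satisfies $W_2(\mu,\gamma)\le C_Kt^3$,
where $C_K$ depends only on $K$.
\end{lemma}

\begin{proof}
Let $b,b'$ be independent copies of $tX$, let $a=\EE b^2$, and let
$p=d\mu/d\gamma$. Given $b$, the variable in question is Gaussian with mean
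$b$ and variance $1-a$. Completing the square therefore gives
$$
\int p^2\,d\gamma=(1-a^2)^{-1/2}\
\EE\exp\Bigl(\frac{2bb'-a(b^2+b'^2)}{2(1-a^2)}\Bigr).
$$
The exponential is $1+bb'-a(b^2+b'^2)/2+(bb')^2/2+O(t^6)$, which has mean
$1-a^2/2+O(t^6)$. The factor in front is $1+a^2/2+O(t^8)$. So
$\int p^2\,d\gamma=1+O(t^6)$, and we apply \eqref{eq_talagrand}.
\end{proof}

\subsection{The Volume in the Presence of a Flat Vector}

\begin{lemma}\label{le_lower}
Fix $K,\lambda>0$ and $0<u<1/\sqrt q$. For a sufficiently small fixed $t>0$,
put
\begin{equation}\label{eq_delta_rho}
\delta=(C_K+1)t^3,\qquad\rho=u+t^2(\lambda/d-u)-t^3 .
\end{equation}
If $n$ is large, $G$ is tree-like, and some $K$-flat $f$ has
$|\ip f{Af}|\ge\lambda N$, then
$$
\vol\cY_G(\delta,\rho)\ge(2\pi\ee)^{N/2}(1-u^2)^{dN/4}\,\ee^{-(t^2/2+t^3)N}.
$$
\end{lemma}

\begin{proof}
Let $\pm$ be the sign of $\ip f{Af}$, and take $\Sigma$ from
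Lemma~\ref{le_field} with parameter $\pm u$. For $v\in V_B$ put
$$
s_v=\|f_v\|^2/n,\qquad a_v=(1-t^2s_v)^{1/2};
$$
thus $s_v\le K^2$ and $\sum_vs_v=m$. Let $D$ be the diagonal matrix equal to
$a_v$ on the fibre over $v$. Keeping $G$ and $f$ fixed, consider
$$
Y=D\Sigma^{1/2}\xi+tf,
$$
where $\xi\in\reals^{V_G}$ is standard Gaussian. We claim that
$Y\in\cY_G(\delta,\rho)$ with probability $1-o(1)$, uniformly in $(G,f)$. By
compactness it suffices to check this along sequences of pairs $(G,f)$, with
$n\to\infty$, for which each $L_{f_v}$ converges weakly to the law of some
$X_v$. Note that $|X_v|\le K$, $\EE X_v=0$, and $s_v\to\EE X_v^2$.

First, let $\mu_v$ be the law that Lemma~\ref{le_third} associates to $X_v$.
Let $\varphi$ be smooth with compact support, or let $\varphi(z)=z^2$. For
$x$ over $v$, the entry $Y(x)$ has the law of
$a_v(\Sigma_{xx})^{1/2}\zeta+tf(x)$. So by Lemma~\ref{le_field} the mean of
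$\int\varphi\,dL_{Y_v}$ tends to $\int\varphi\,d\mu_v$, and by
\eqref{eq_poincare} its variance is $O(1/n)$. Hence
$W_2(L_{Y_v},\mu_v)\to0$ in probability. By Lemma~\ref{le_third}, $Y$ is
$\delta$-Gaussian with probability $1-o(1)$.

Second, since $a_va_w=1-t^2(s_v+s_w)/2+O(t^4)$ and $B$ is regular,
Lemma~\ref{le_field} gives
\begin{align*}
\pm\EE\ip Y{AY}
&=un\sum_{e\in\Edir_B}a_{e_-}a_{e_+}+t^2|\ip f{Af}|+o(N)\\
&\ge dN\bigl(u(1-t^2)+t^2\lambda/d-O(t^4)-o(1)\bigr),
\end{align*}
where the constant in $O(t^4)$ depends only on $K$. For small $t$ and large
$n$ this is at least $(\rho+t^3/2)dN$. By \eqref{eq_poincare} the variance
of $\ip Y{AY}$ is $O(N)$, so Chebyshev's inequality proves the claim.

Thus, with probability at least $1/2$, both $Y\in\cY_G(\delta,\rho)$ and
$\|\xi\|^2\ge N-N^{2/3}$. At the point corresponding to $\xi$, the density
of $Y$ equals $(2\pi)^{-N/2}\ee^{-\|\xi\|^2/2}/\det(D\Sigma^{1/2})$. Hence
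$$
\vol\cY_G(\delta,\rho)\ge
(2\pi\ee)^{N/2}\,\ee^{-o(N)}\,(\det D)(\det\Sigma)^{1/2}.
$$
Finally, $\log\det D=(n/2)\sum_v\log(1-t^2s_v)=-(t^2/2+O(t^4))N$, and
$\det\Sigma$ is given by Lemma~\ref{le_field}.
\end{proof}

\subsection{Proof of Lemma~\ref{le_flat}}

\begin{proof}[Proof of Lemma~\ref{le_flat}]
Since $\lambda>2\sqrt q$, we can choose $0<u<1/\sqrt q$ so close to
$1/\sqrt q$ that
$$
1-\lambda u+qu^2<0 .
$$
Take $\delta,\rho$ as in \eqref{eq_delta_rho}; for small $t$ we have
$\delta\le1$ and $0<\rho\le3/4$. By Lemmas~\ref{le_upper}
and~\ref{le_lower} and Markov's inequality, for large $n$ the probability
that $G$ is tree-like and has a $K$-flat $f$ with $|\ip f{Af}|\ge\lambda N$
is at most $\ee^{c(t)N}$, where
\begin{align*}
c(t)&=\frac d4\log\frac{1-\rho^2}{1-u^2}+\frac{t^2}2+t^3+10d\delta\\
&=\frac{t^2}2\Bigl(1-\frac{u(\lambda-ud)}{1-u^2}\Bigr)+O(t^3)
=\frac{1-\lambda u+qu^2}{2(1-u^2)}\,t^2+O(t^3).
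\end{align*}
Fix $t$ so small that $c(t)<0$. Since $G$ is tree-like with probability
$1-O(n^{-r})$, the lemma follows.
\end{proof}

\section{Proof of Theorems~\ref{th_main} and~\ref{th_prob}}\label{se_proof}

\begin{proof}[Proof of Theorem~\ref{th_prob}]
Put $\theta=\epsilon/(4d+1)$ and $\Lambda=\nu+q/\nu\ge2\sqrt q$. Take
$\alpha$ from Lemma~\ref{le_small}, decreased if necessary so that
$\alpha\le\theta$, and set
$$
M_0=\sqrt{m/\alpha},\qquad M_1=\ee^{1/\theta}M_0,\qquad
K=2M_1/\sqrt\theta,\qquad\lambda=\Lambda+\theta .
$$
With probability $1-O(n^{-r})$ the conclusions of Lemmas~\ref{le_small}
and~\ref{le_flat} both hold. Assume that they do, and that alternative~(1)
of the theorem fails. Let $f$ be a new eigenvector with $\|f\|^2=N$.

For $M>0$ let $h_M=\max(-M,\min(M,f))$ and $g_M=f-h_M$. Then
$$
\int_0^\infty\|g_M\|_1\,dM=\frac{\|f\|^2}2=\frac N2,
\qquad\text{whereas}\qquad
\int_{M_0}^{M_1}\frac{\theta N}{M}\,dM=N .
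$$
So some $M\in[M_0,M_1]$ has $M\|g_M\|_1\le\theta N$. Write $g=g_M$, $h=h_M$,
and $h'=h-Ph$. Since $P$ commutes with $A$,
$$
\ip f{Af}=\ip g{Ag}+2\ip g{Ah}+\ip{Ph}{APh}+\ip{h'}{Ah'} .
$$
We bound the four terms.
\begin{enumerate}
\item The support of $g$ has at most $N/M_0^2=\alpha n$ vertices, so
$|\ip g{Ag}|\le\lambda\|g\|^2$ by Lemma~\ref{le_small}.
\item We have $2|\ip g{Ah}|\le2dM\|g\|_1\le2d\theta N$.
\item Since $f$ is new, $Ph=-Pg$. The Cauchy--Schwarz inequality on each
fibre gives $\|Pg\|^2\le\alpha\|g\|^2\le\theta N$. So
$|\ip{Ph}{APh}|\le d\theta N$.
\item The vector $h'$ is new, and $\|h'\|_\infty\le2M_1$. Either
$\|h'\|^2\le\theta N$, or $\sqrt N\,h'/\|h'\|$ is $K$-flat and
Lemma~\ref{le_flat} applies. In both cases
$|\ip{h'}{Ah'}|\le\lambda\|h'\|^2+d\theta N$.
\end{enumerate}
As $gh\ge0$ pointwise, $\|g\|^2+\|h'\|^2\le\|g\|^2+\|h\|^2\le N$. Therefore
$$
|\ip f{Af}|\le(\lambda+4d\theta)N=(\Lambda+\epsilon)N,
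$$
which is alternative~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main}]
The random variable whose mean is $\cE_n(\nu,r,\epsilon)$ is at most $mn$.
By Theorem~\ref{th_prob} it is nonzero with probability $O(n^{-r})$. Hence
$\cE_n(\nu,r,\epsilon)=O(n^{1-r})$ for every $\epsilon>0$.
\end{proof}

\section{Matching Bounds in Terms of $\ttang$}\label{se_matching}

The lower bound below follows the usual argument that a tangle forces a
large eigenvalue \cite{friedman_alon,FK5}; we include it for completeness.

Consider a finite graph with a map to $B$ that is injective on the directed
edges leaving each vertex. For $n$ large in terms of its size, it embeds
over $B$ in some cover in $\cC_n(B)$ unless it has more half-loops above
some half-loop than the model permits or, in a cyclic model, a cycle lying
above a single whole-loop. In particular, a fixed graph that does not occur
is absent from $G$ for all large $n$.

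\begin{proof}[Proof of Corollary~\ref{co_matching}]
Write $\tau=\ttang$. Choose $\nu>\sqrt q$ with
$\nu+q/\nu\le2\sqrt q+\epsilon/2$, and apply Theorem~\ref{th_prob} with
$r=\tau$ and with $\epsilon/2$ in place of $\epsilon$. Alternative~(1)
involves finitely many tangles, none of which occurs. This gives the upper
bound.

For the lower bound, take a connected $\psi$ of order $\tau$ that occurs and
has $\mu=\mu_1(\psi)>\sqrt q$. Let $F\ge0$ be an eigenvector of $H_\psi$ for
$\mu$, and put $f(x)=\sum_{e_-=x}F(e)$. Then $\mu F(e)=f(e_+)-F(\iota e)$.
Summing this over the $e$ with head $x$, and over those with tail $x$, we
find that
$$
(A_\psi f)(x)=\bigl(\mu+(\deg_\psi(x)-1)/\mu\bigr)f(x).
$$
Attach infinite trees to $\psi$ so as to make it a cover of $B$, and extend
$f$ by dividing by $\mu$ at each step away from $\psi$. The result is an
eigenfunction with eigenvalue $\mu+q/\mu>2\sqrt q$, and it is square
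summable because $\mu^2>q$. For small $\epsilon$, cutting the trees at a
large depth therefore gives a finite connected graph $\psi'$ and a unit
vector $f'\ge0$ with $\ip{f'}{A_{\psi'}f'}>2\sqrt q+2\epsilon$. The graph
$\psi'$ has order $\tau$, and it occurs by the criterion above. If
$\psi'\subset G$, then $\|Pf'\|=O(n^{-1/2})$, so for large $n$ the graph $G$
has a new eigenvalue greater than $2\sqrt q+\epsilon$.

Let $Z$ count the embeddings of $\psi'$ in $G$ over $B$. Each
fibre-preserving injection of the vertices gives an embedding with
probability at least $n^{-\#E_{\psi'}}$, so $\EE Z\ge cn^{-\tau}$ for some
$c>0$. A union of two copies of $\psi'$ is either disjoint or connected, and
in both cases has order at least $\tau$. So $\EE Z^2=O(n^{-\tau})$ by
Lemma~\ref{le_count}. Hence
$\Prob[Z>0]\ge(\EE Z)^2/\EE Z^2\ge C'n^{-\tau}$.
\end{proof}

\end{document}
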